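\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\crit}{{\mathrm{cr}}}
\newcommand{\hyp}{{\mathrm{hyp}}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\MD}{\operatorname{MD}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\mod}{\operatorname{mod}}

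\begin{document}

\title[Dimension spectrum and critical exponents]{Dimension spectrum and critical exponents\\ of quadratic Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hausdorff dimensions of the Julia sets of Feigenbaum quadratic polynomials are dense in $[1,2]$, already for stationary combinatorics. Every number in $(1,2]$ is the dimension of the Julia set of an infinitely renormalizable quadratic polynomial with {\it a priori} bounds. We also prove that the Poincar\'e critical exponent equals the hyperbolic dimension for every quadratic-like map. If the Julia set has zero area and there are no Siegel disks, this number is the Hausdorff dimension as well. Avila and Lyubich had obtained these equalities for Feigenbaum maps.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

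A connected planar fractal has Hausdorff dimension between $1$ and $2$, and for any natural class of such sets one would like to know which values occur. Consider the Julia sets of {\it Feigenbaum} polynomials, that is, of the maps $P_c:z\mapsto z^2+c$ that are infinitely renormalizable of bounded type with {\it a priori} bounds. For a long time the expected answer was the single value $2$. Avila and Lyubich \cite[Theorem A]{AL1} showed that some value below $2$ occurs. They also found values close to $1$ \cite{AL2}, and later the value $2$ itself \cite{AL3}. We show that there are no gaps between these extremes.

\begin{thmA}[Dimension Spectrum]
\hfill
\begin{enumerate}
\item[(i)] The Hausdorff dimensions of the Julia sets of Feigenbaum quadratic polynomials with stationary combinatorics form a dense subset of $[1,2]$.
\item[(ii)] For every $d\in(1,2]$ there is an infinitely renormalizable polynomial $P_c$ with a priori bounds such that
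$$\area J(P_c)=0\quad\text{and}\quad \HD(J(P_c))=d.$$
Such parameters $c$ accumulate on every Misiurewicz parameter $c_0$ with $\HD(J(P_{c_0}))<d$.
\end{enumerate}
\end{thmA}

The range in (ii) is optimal, since $d=1$ is excluded by Zdunik's theorem \cite{Z}. The last assertion fails for $d<\HD(J(P_{c_0}))$, by semicontinuity of the hyperbolic dimension. The examples in (ii) have unbounded type; we do not know whether every $d$ is attained in bounded type.

\medskip
To compute a dimension exactly, we compare it with three other quantities attached to a polynomial-like map $f:U\to V$ with Julia set $J$, filled Julia set $K$ and postcritical set $\OO$:

\smallskip\noindent$\bullet$ The {\it critical exponent} $\de_\crit$, which is the exponent of convergence of the {\it Poincar\'e series}
$$\Xi_\de(z)=\sum_{n\ge0}\ \sum_{f^ny=z}|Df^n(y)|^{-\de},\qquad z\in V\smallsetminus(K\cup\OO).$$

\noindent$\bullet$ The {\it hyperbolic dimension} $\HD_\hyp(J)$, which is the supremum of $\HD(X)$ over invariant hyperbolic sets $X\subset J$.

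\smallskip\noindent$\bullet$ The {\it minimal exponent} $\de_*$ of a conformal measure on $J$.

\smallskip
By \cite[Theorem C]{AL1}, these numbers coincide for Feigenbaum maps, and they equal $\HD(J)$ when $\area J=0$. It turns out that no assumption on the combinatorics or the geometry of renormalization is needed.

\begin{thmB}[Critical Exponents and Dimensions]
For every quadratic-like map,
$$\de_\crit=\de_*=\HD_\hyp(J).$$
If $\area J=0$ and the map has no Siegel disks, then also $\HD_\hyp(J)=\HD(J)$. If $K$ is connected and has zero area, then the Minkowski dimension $\MD(J)$ exists and has the same value.
\end{thmB}

This covers Cremer maps, infinitely renormalizable maps without {\it a priori} bounds, and maps whose critical orbit is dense in $J$. It was suggested in \cite[\S1.2]{AL3} that zero area alone might force $\de_\crit=\HD_\hyp=\HD$ for rational maps. Theorem B confirms this in the quadratic family, apart from the last equality for Siegel maps. The area assumption cannot be dropped \cite{AL3}.

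In higher degree we need one topological assumption.

\begin{thmC}[Arbitrary Degree]
Let $f$ be a polynomial-like map with $J\not\subset\OO$. Then $\de_\crit=\de_*=\HD_\hyp(J)$. If moreover $K$ is connected and has zero area, this number equals $\HD(J)$ and $\MD(J)$.
\end{thmC}

\subsection{Methods}

Theorem C comes from a counting argument in the spirit of Sullivan's shadow lemma. The preimages of a small disk outside $K$ are disjoint. When the disk can be pulled back univalently together with a piece of $J$, each preimage has a definite share of the minimal conformal measure next to it, so there cannot be many preimages of a given size.

If the critical orbit is dense, no piece of $J$ works for all inverse branches. We then choose a piece for each branch separately, avoiding its critical values, much as Przytycki \cite{P2} chooses base points. The key observation is that the critical values of a branch of size $r$ occupy very few puzzle pieces, however large its degree. The choice therefore costs only a power of $\log(1/r)$.

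For Theorem A we use a recursive estimate across renormalization levels. This idea comes from \cite{AL1,AL2}, where the recursion is quadratic and concerns the Poincar\'e series. Ours is linear and concerns the masses that a subconformal measure gives to consecutive levels. It shows that tuning by a tiny Mandelbrot copy near a Misiurewicz parameter produces, up to a small error, the larger of the outer and inner dimensions. The same estimate applies when the inner map has a Cantor Julia set, whose dimension can be prescribed freely. This is the source of the intermediate values.

\subsection{Some history}

Apart from \cite{AL1,AL2,AL3}, the dimension of Feigenbaum Julia sets has been studied with computer assistance. For the period doubling polynomial it is less than $2$ by Dudko and Sutherland \cite{DS}, and lower bounds were obtained by Dudko, Gorbovickis and Tucker \cite{DGT}. Among Feigenbaum {\it quadratic-like} maps one can vary the dimension continuously by quasiconformal deformation \cite[\S7]{AL1}. Feigenbaum polynomials admit no such deformations.

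The equality $\de_*=\HD_\hyp$ is due to Denker and Urba\'nski \cite{DU} and Przytycki \cite{P1}. The relation between $\de_\crit$ and the Minkowski dimension was found by Bishop \cite{B}. Poincar\'e exponents of general rational maps were studied in \cite{P2}. Equality of all these quantities is known for geometrically finite maps \cite{Mc3}, and under expansion assumptions along the critical orbits, by Graczyk and Smirnov \cite{GS} and Rivera-Letelier and Shen \cite{RS1}; see also \cite{RS2}. An extension beyond Feigenbaum maps was announced in \cite[\S10]{AL1}.

Continuity of the dimension at Misiurewicz parameters along suitable approaches was proved by McMullen \cite{Mc3} and Rivera-Letelier \cite{RL}. Parameters whose critical point escapes from a little quadratic-like map form the decorations of little Mandelbrot copies; see \cite{DBDS}.

\subsection{Organization of the paper}

In \S\ref{background} we list the results that we use. Theorems B and C are proved in \S\ref{exponent}. The recursive estimate is derived in \S\ref{recursive}, and Theorem A is deduced from it in \S\ref{spectrum}. We close with some open problems in \S\ref{problems}.

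\section{Background}\label{background}

\subsection{Notations and terminology}

We write $\D_r(z)$ for the open disk of radius $r$ about $z$, $\D_r=\D_r(0)$, and $M$ for the Mandelbrot set. The letter $C$ denotes positive constants that may change from line to line, and $a\asymp b$ means $C^{-1}\le a/b\le C$. The postcritical set $\OO$ is the closure of the orbits of the critical values. By the Koebe Distortion Lemma, convergence of $\Xi_\de(z)$ depends only on the component of $V\smallsetminus\OO$ containing $z$, and is locally uniform.

For quadratic-like maps, straightening and renormalization we follow \cite[\S2]{AL1}; see also \cite{DH,Mc1}. The critical point of a quadratic-like map is placed at $0$.

\subsection{Hyperbolic dimension and conformal measures}

A probability measure $\mu$ on $J$ is {\it $\de$-conformal} if $\mu(fE)=\int_E|Df|^\de d\mu$ whenever $f|E$ is injective. Its support is $J$.

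\begin{thm}[\cite{DU,P1,Su}]\label{DU}
For any polynomial-like map, $0<\HD_\hyp(J)=\de_*\le\de_\crit\le2$, and there exists a $\de_*$-conformal measure.
\end{thm}

We abbreviate $\de(f)=\HD_\hyp(J(f))$ and $\de(c)=\de(P_c)$. The following facts are standard (see \cite{PU,Sh}).
\begin{enumerate}
\item[(H1)] If $\de(f)>t$, there is an invariant hyperbolic set $X$ of dimension $s>t$ whose $s$-dimensional Hausdorff measure is positive and finite.
\item[(H2)] The function $\de(f)$ is lower semicontinuous. If $h$ is a polynomial-like restriction of an iterate of $f$, then $\de(h)\le\de(f)$.
\item[(H3)] On $\D_4\smallsetminus M$ the function $\de(c)$ takes every value in $[1,2)$.
\end{enumerate}
To see (H3), recall that $\de(c)$ is continuous on this connected set of hyperbolic parameters. It is less than $1$ near $|c|=4$, where $|DP_c|>2$ on $J$. Its supremum is $2$ by (H2) and Shishikura's theorem \cite{Sh} that $\de(c)=2$ for some $c\in\partial M$.

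\subsection{Neutral fixed points}

\begin{thm}[Dudko and Lyubich {\cite[Theorem 1.2]{DL}}]\label{hedgehog}
A quadratic polynomial with an irrationally indifferent fixed point has a compact invariant set that contains the critical point and on which the polynomial is injective.
\end{thm}

We use this only for the maps in Theorem B that have such a fixed point.

\subsection{The puzzle and the principal nest}\label{puzzle}

Let $f$ be a quadratic-like map with connected Julia set and both fixed points $\alpha,\beta$ repelling. Assume that the critical orbit does not land at $\alpha$. Straightening provides $f$ with a Yoccoz puzzle \cite{Mi}. The open pieces of depth $0$ are cut out by an equipotential and the rays landing at $\alpha$. The pieces of depth $d$ are the components of their preimages under $f^d$. Any two pieces are nested or disjoint, and each piece meets $J$.

Let $Y^d$ be the {\it critical} piece of depth $d$, the one containing $0$. By Yoccoz's theorem, $\diam Y^d\to0$ if $f$ is not renormalizable. The piece $Y=Y^0$ contains $\beta$ but not the critical value, and $Y\smallsetminus K$ is connected. The branch of $f^{-1}$ fixing $\beta$ maps $Y$ compactly into itself.

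Suppose that $0$ is recurrent. Given a critical piece $V^0$, let $p_m$ be the first return time of $0$ to $V^m$, and let $V^{m+1}$ be the critical piece that $f^{p_m}$ maps onto $V^m$. Then $p_m\le p_{m+1}$, and the depths $e_m$ of the $V^m$ satisfy $e_{m+1}=e_m+p_m$. We need only the following weak form of Lyubich's theorem on the growth of moduli.

\begin{thm}[\cite{L}]\label{bounds}
If $f$ is not renormalizable, then $V^0$ can be chosen so that the moduli $\mod(V^m\smallsetminus\overline{V^{m+1}})$ are bounded away from $0$ over all $m\ge1$ with $p_{m-1}<p_m$.
\end{thm}

\section{Critical exponent and hyperbolic dimension}\label{exponent}

\subsection{Counting univalent branches}

Let $f:U\to V$ be polynomial-like with $V$ bounded, and fix $z\in V\smallsetminus(K\cup\OO)$. Let $\ZZ$ be the set of iterated preimages of $z$. For $y\in\ZZ$ with $f^ny=z$ put $r_y=|Df^n(y)|^{-1}$, so that $\Xi_\de(z)=\sum r_y^\de$. The pullbacks of a small disk about $z$ are univalent and pairwise disjoint. Hence there is $a>0$ such that
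\begin{equation}\label{disjoint}
\text{the disks }\D_{ar_y}(y)\subset V\smallsetminus K,\ y\in\ZZ,\text{ are pairwise disjoint.}
\end{equation}
In particular the $r_y$ are bounded.

Let $D\subset V$ be a topological disk that contains $z$ and meets $J$. Call $y\in\ZZ$ {\it $D$-univalent} if the branch of $f^{-n}$ taking $z$ to $y$ extends to a univalent map $\phi_y$ on $D$.

\begin{lem}\label{count}
The number of $D$-univalent $y$ with $r_y\ge r$ is at most $Cr^{-\de_*}$.
\end{lem}

\begin{proof}
Let $\mu$ be a $\de_*$-conformal measure, and let $E\subset D$ be a compact set with $\mu(E)>0$. Consider the $D$-univalent $y$ with $r\le r_y<2r$. By the Koebe Distortion Lemma,
$$\phi_y(E)\subset\D_{Cr}(y),\qquad \mu(\phi_y(E))\ge C^{-1}r^{\de_*}.$$
By (\ref{disjoint}), the disks $\D_{Cr}(y)$ have bounded intersection multiplicity. Since $\mu(J)=1$, there are at most $Cr^{-\de_*}$ of them. Now sum over dyadic scales.
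\end{proof}

The next lemma is Bishop's inequality \cite{B} in our setting.

\begin{lem}\label{bishop}
If $K$ is connected and $\area K=0$, then the upper Minkowski dimension of $J$ is at most $\de_\crit$.
\end{lem}

\begin{proof}
The orbit of any $x\in U\smallsetminus K$ lands in the closure of $U\smallsetminus f^{-1}U$, a compact subset of $V\smallsetminus K$. Join the landing point to $z$ by a chain of boundedly many disks of definite size in $V\smallsetminus K$, and pull the chain back to $x$. Since $\OO\subset K$, the Koebe Lemma gives $y\in\ZZ$ with $|x-y|\le Cr_y$ and $r_y\le C\dist(x,K)$. As $\area K=0$, for $\de\le2$ the area of the $\eps$-neighborhood of $J$ is at most
$$C\sum_{r_y\le C\eps}r_y^2\le C\eps^{2-\de}\,\Xi_\de(z).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem C]
Take a disk $D\subset V\smallsetminus\OO$ centered on $J$, and a point $z\in D\smallsetminus K$. Every $y\in\ZZ$ is $D$-univalent, so $\de_\crit\le\de_*$ by Lemma \ref{count}. Theorem \ref{DU} gives the first assertion. The second follows from Lemma \ref{bishop}, since $\HD_\hyp(J)\le\HD(J)$ and $\HD(J)$ does not exceed the lower Minkowski dimension.
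\end{proof}

\subsection{Dense critical orbits}

Until \S\ref{conclusion} we assume that $f$ is quadratic-like and $J\subset\OO$. Then $0\in J$, and the critical orbit is dense in $J$. In particular $K$ is connected, and $0$ is recurrent and not preperiodic.

\begin{lem}
Both fixed points of $f$ are repelling, and $f$ is not renormalizable.
\end{lem}

\begin{proof}
By straightening we may assume that $f$ is a polynomial. An attracting or parabolic point would attract the critical orbit. An irrationally indifferent fixed point is excluded by Theorem \ref{hedgehog}, since $f$ is not injective on $J$.

If $f$ were renormalizable with period $p$, the $p$ little filled Julia sets would cover $\OO\supset J$. One of them would contain a relatively open subset of $J$, and, being $f^p$-invariant, all of $J$. But $f^p$ has degree $2$ on it and degree $2^p$ on $J$.
\end{proof}

So \S\ref{puzzle} applies. We choose the base point $z$ in $Y\smallsetminus K$.

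Let $y\in\ZZ$ with $f^ny=z$, and let $W$ be the piece of depth $n$ containing $y$. Let $d_1<\dots<d_N$ be the numbers $d\in[1,n]$ for which $f^{n-d}(W)=Y^d$. The critical values of the branched covering $f^n:W\to Y$ are the points $f^{d_i}(0)$. Consider the {\it gaps} $q_i=d_{i+1}-d_i$. By definition, $q_i$ is the first positive time at which the image of $Y^{d_{i+1}}$ is critical, and
\begin{equation}\label{gap}
f^{q_i}(0)\in f^{q_i}(Y^{d_{i+1}})=Y^{d_i}.
\end{equation}
We make no attempt to bound $N$. Instead, let $R(y)$ be the number of {\it distinct} gaps.

\begin{lem}\label{clusters}
For any $l\ge1$, the critical values of $f^n:W\to Y$ lie in at most $(R(y)+1)(l+1)$ pieces of depth $l$.
\end{lem}

\begin{proof}
The gaps do not decrease. Indeed, if $q_i<q_{i-1}$, then by (\ref{gap}) the piece $f^{q_i}(Y^{d_i})$ meets the deeper piece $Y^{d_i}$. So it is critical, contrary to the definition of $q_{i-1}$.

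We may assume $N\ge2$. Then the sequence $(d_i)$ is a union of $R(y)$ arithmetic progressions of consecutive terms. Let $d,d+q,\dots,d+kq$ be one of them. For $0\le j\le k$, the map $f^{jq}$ sends $Y^{d+kq}$ onto $Y^{d+(k-j)q}$, so the latter piece contains both $0$ and $f^{jq}(0)$. Hence $f^d(0)$ and $f^{d+jq}(0)$ lie in the same piece of depth $(k-j)q$. For $j\le k-l$ they lie in the same piece of depth $l$. Thus each progression accounts for at most $l+1$ pieces.
\end{proof}

\begin{lem}\label{few gaps}
$R(y)\le C\log(C/r_y)$.
\end{lem}

\begin{proof}
At most $e_1$ indices $i$ satisfy $d_{i+1}\le e_1$, so we may assume $d_N>e_1$. For any other index, let $m\ge1$ be such that $e_m<d_{i+1}\le e_{m+1}$. We claim that
$$d_i\le e_m\quad\text{and}\quad p_{m-1}\le q_i\le p_m.$$
If $d_i>e_m$, then $q_i<p_m$ and $f^{q_i}(0)\in V^m$ by (\ref{gap}), which is impossible. If $q_i<p_{m-1}$, then $d_i>e_{m-1}$ and $f^{q_i}(0)\in V^{m-1}$, which is impossible too. If $q_i>p_m$, then $f^{p_m}(Y^{d_{i+1}})$ has depth at most $e_m$ and contains $f^{p_m}(0)\in V^m$. It is therefore critical, contrary to the definition of $q_i$.

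By the first inequality, different $i$ give different $m$. Let $e_k<d_N\le e_{k+1}$, and let $b$ be the number of $m\in[1,k]$ with $p_{m-1}<p_m$. These $m$ account for at most $b$ gaps. For the other $m$ the gap equals $p_m$, which takes at most $b+1$ values. So
$$R(y)\le e_1+2b+1.$$

The orbit of $y$ visits $Y^{d_N}\subset V^k$. For $m<k$ let $n_m$ be its first landing time in $V^{m+1}$, and let $W'_m\supset W_m\ni y$ be the pullbacks of $V^m\supset V^{m+1}$ under $f^{n_m}$. The map $f^{n_m}:W'_m\to V^m$ is univalent. Otherwise $f^j(W_m')$ would be critical for some $j<n_m$. Then $n_m-j\ge p_m$, so this piece would lie in $V^{m+1}$, contrary to the choice of $n_m$.

Since $n_{m+1}\ge n_m$, we have $W'_{m+1}\subset W_m$. By Theorem \ref{bounds}, $W_{k-1}$ is surrounded in $V$ by $b-1$ disjoint annuli of definite modulus. By the Gr\"otzsch inequality, $\diam W_{k-1}\le Ce^{-b/C}$. This piece contains $y$ and meets $K$, so its diameter is at least $ar_y$ by (\ref{disjoint}). Hence $b\le C\log(C/r_y)$.
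\end{proof}

\begin{prop}\label{dense}
For small $r$, the number of $y\in\ZZ$ with $r_y\ge r$ is at most $r^{-\de_*}\log^C(1/r)$.
\end{prop}

\begin{proof}
Let $g:Y\to Y$ be the branch of $f^{-1}$ fixing $\beta$; the sets $g^j(Y)$ shrink to $\beta$. Take $x\in Y\smallsetminus\{\beta\}$ with $f^j(x)=\beta$. Since $0$ is not preperiodic, $f^j$ has a local inverse $\psi$ with $\psi(\beta)=x$. For a large $l$, fixed from now on, the branches $g_1=g^l$ and $g_2=\psi\circ g^{l-j}$ of $f^{-l}$ map $Y$ onto two distinct pieces inside $Y$. For $w\in\{1,2\}^k$ let $g_w=g_{w_1}\circ\dots\circ g_{w_k}$. The sets $g_w(Y)$ are $2^k$ distinct pieces of depth $kl$.

By Lemmas \ref{clusters} and \ref{few gaps}, there is $k\le C\log\log(1/r)$ such that for every $y$ with $r_y\ge r$, some piece $g_w(Y)$ contains no critical value of $f^n:W\to Y$.

Fix paths $\gamma_1,\gamma_2\subset Y\smallsetminus K$ from $z$ to $g_1(z),g_2(z)$. The paths $g_{w_1}\circ\dots\circ g_{w_i}(\gamma_{w_{i+1}})$, $0\le i<k$, form a path in $Y\smallsetminus K$ from $z$ to $g_w(z)$. Lift it by $f^n$ starting at $y$. The lift stays in $W$. Its $k$ parts join points $y=y_0,y_1,\dots,y_k=y'$ of $\ZZ$. By the choice of $w$, the point $y'$ is $Y$-univalent.

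The part from $y_i$ to $y_{i+1}$ is a lift of $\gamma_1$ or $\gamma_2$ by $f^{n+il}$. These two paths avoid $\OO$, so the Koebe Lemma gives $r_{y_{i+1}}\asymp r_{y_i}$ and $|y_{i+1}-y_i|\le Cr_{y_i}$. Therefore
$$C^{-k}\le r_{y'}/r_y\le C^k,\qquad |y-y'|\le C^kr_{y'}.$$
By (\ref{disjoint}) and comparison of areas, at most $C^k$ points $y$ give the same $y'$, with a larger $C$. Lemma \ref{count} with $D=Y$ bounds the number of possible $y'$ by $C(C^k/r)^{\de_*}$. Since $k\le C\log\log(1/r)$, the result follows.
\end{proof}

\subsection{Proof of Theorem B}\label{conclusion}

The equality $\de_\crit=\de_*=\HD_\hyp(J)$ follows from Theorem C if $J\not\subset\OO$, and from Proposition \ref{dense} and Theorem \ref{DU} otherwise. If $K$ is connected and has zero area, Lemma \ref{bishop} shows that $\HD(J)$ and $\MD(J)$ have the same value.

Suppose now that $\area J=0$ and that there are no Siegel disks. The only case left is the classical one in which the critical point escapes or converges to an attracting or parabolic cycle. Then every $x\in J$ outside a countable set has infinitely many iterates at a definite distance from $\OO$. Pulling back disks about these iterates, we get $\mu(\D_r(x))\ge C^{-1}r^{\de_*}$ for arbitrarily small $r$, where $\mu$ is $\de_*$-conformal. By the Vitali covering lemma, $\HD(J)\le\de_*$. \qed

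\section{Recursive linear estimates}\label{recursive}

\subsection{Subconformal measures}

Let $\UU=\D_{10}$, $\VV=\D_{200}$ and $\A=\VV\smallsetminus\UU$. For $|c|\le5$, we say that $g$ is {\it $\eta$-close to $P_c$} if $g$ is even and holomorphic on $\VV$ and $|g-P_c|\le\eta$ there. For small $\eta$, such a map sends $\overline\UU$ into $\VV$ and restricts to a quadratic-like map over $\D_{50}$.

A finite non-atomic measure $\nu$ on $\VV$ is {\it $s$-subconformal} for $g$ if $\nu(gE)\ge\int_E|Dg|^sd\nu$ for all Borel sets $E\subset\UU$ on which $g$ is injective. Then
\begin{equation}\label{transfer}
\nu(E)\le\int\sum_{y\in E,\ g^jy=x}|Dg^j(y)|^{-s}\,d\nu(x)\qquad\text{if }E,gE,\dots,g^{j-1}E\subset\UU.
\end{equation}
We have two examples in mind: the Hausdorff measure on a set $X$ as in (H1), and the area restricted to $J$, for which $s=2$.

\begin{lem}\label{outer}
Let $c\in\D_4$ be a Misiurewicz parameter or lie outside $M$, and let $\de(c)<t\le2$. There is $C$ such that for every small $\rho>0$ there are $\eta>0$ and $C_\rho$ with the following property. If $g$ is $\eta$-close to $P_c$, $s\in[t,2]$, and $\nu$ is $s$-subconformal for $g$, then
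$$\nu(\VV)\le C\nu(\D_\rho)+C_\rho\,\nu(\A).$$
\end{lem}

\begin{proof}
Let $S_n(x)$ be the sum of $|Dg^n(y)|^{-s}$ over the $y$ with $g^ny=x$ and $y,\dots,g^{n-1}y\in\overline\UU\smallsetminus\D_\rho$.

First let $g=P_c$. The set $\OO$ is discrete and does not contain $0$. By Theorem C, $\Xi_t$ converges locally uniformly on $\C\smallsetminus\OO$, and hence so does $\Xi_s$, uniformly in $s\in[t,2]$. Thus $\sum_nS_n\le C$ on $\overline\D_\rho$, with $C$ independent of $\rho$.

Orbits that stay in $\overline\UU\smallsetminus\D_\rho$ are uniformly expanding. So the inverse branches counted in $S_n(x)$ extend univalently to a disk about $x$ whose radius is independent of $n$ and $x$. By the Koebe Lemma, $S_n(x)$ is bounded by a constant times the $n$th term of the Poincar\'e series at one of finitely many points outside $\OO$. We can therefore fix $n$ with $\sup S_n\le1/4$ for all $s\in[t,2]$.

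The sums $S_0,\dots,S_n$ are upper semicontinuous in $(g,s,x)$. Hence, for $g$ sufficiently close to $P_c$, we have $\sup S_n\le1/2$, and $\sum_{j<n}S_j$ is at most $2C$ on $\D_\rho$ and is bounded on $\VV$. Since $S_{j+in}\le2^{-i}S_j$, the full sum $\sum_jS_j$ is at most $4C$ on $\D_\rho$ and at most $C_\rho$ on $\VV$.

Now apply (\ref{transfer}) to the set of points that first land in $\D_\rho\cup\A$ at time $j$, and sum over $j$. The points that never land there have measure at most $2^{-i}\nu(\VV)$ for every $i$.
\end{proof}

\subsection{The return map}\label{return}

Fix a Misiurewicz parameter $c_0$ and a number $\eps_1>0$. Let $g$ be $\eta$-close to $P_{c_0}$, with $\eta$ small. We say that $g$ is {\it $p$-free} if
$$g^j(0)\in\D_3\smallsetminus\D_{\eps_1}\quad\text{for }0<j<p.$$
Write $g^j(z)=\psi_j(z^2)$ near $0$ and put $\la_j=\psi_j'(0)$. Orbits in $\D_3\smallsetminus\D_{\eps_1}$ are uniformly expanding for all $g$ close to $P_{c_0}$. So for $j\le p$ the numbers $|\la_j|$ are exponentially large in $j$, and a disk of definite radius about $g^j(0)$ pulls back univalently to $g(0)$. By the Koebe $1/4$-theorem there is $\eps>0$ such that for $1\le j\le p$,
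\begin{equation}\label{univalent}
\psi_j\text{ is univalent on }\D_{\eps/|\la_j|},\qquad z,\dots,g^{j-1}z\in\UU\ \text{ if }|z|^2<\eps/|\la_j|.
\end{equation}
All constants here depend only on $c_0$ and $\eps_1$.

Let $\la=\la_p$. Define the {\it rescaled return map} and its {\it inner parameter} by
$$H(w)=\la\,g^p(w/\la),\qquad c'=H(0).$$
Then $H(w)=\Psi(w^2)$, where $\Psi$ is univalent on $\D_{\eps|\la|}$ and $\Psi'(0)=1$. By the Koebe Lemma, for large $p$ we have $|H-P_{c'}|\le C/|\la|$ on $\VV$, and $H-P_{c'}\to0$ locally uniformly on $\C$ as $p\to\infty$. Moreover, there is a small $\kappa>0$ such that
\begin{equation}\label{quadratic}
|H(w)-c'-w^2|\le\frac{|w|^2}{100},\qquad|DH(w)-2w|\le\frac{|w|}{50}\qquad\text{for }|w|\le L:=\kappa|\la|^{1/2}.
\end{equation}

If $\nu$ is $s$-subconformal for $g$, let $\hat\nu$ be its push-forward under $z\mapsto\la z$. Inequality (\ref{transfer}) holds for $H$ and $\hat\nu$ with $\D_L$ in place of $\UU$. In particular, $\hat\nu|\VV$ is $s$-subconformal for $H$.

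\begin{lem}\label{linear}
Let $\de(c_0)<t\le2$. There are $\eta>0$ and $C\ge1$ such that the following holds for all large $p$. Let $g$ be $\eta$-close to $P_{c_0}$ and $p$-free, with $|c'|\le5$. Let $\nu$ be $s$-subconformal for $g$, $s\in[t,2]$. Then
\begin{align}
\hat\nu(\D_L\smallsetminus\UU)&\le C|\la|^{-1/4}\nu(\VV),\label{up}\\
\nu(\VV)&\le C\bigl(\nu(\A)+\hat\nu(\VV)\bigr).\label{down}
\end{align}
\end{lem}

\begin{proof}
Note that $s>\de(c_0)=\HD(J(P_{c_0}))\ge1$. On $Z=\D_L\smallsetminus\UU$ the map $H$ is two-to-one, and (\ref{quadratic}) gives
\begin{equation}\label{Z}
0.94|w|^2\le|H(w)|\le1.06|w|^2,\qquad|DH(w)|\ge|w|\ge10.
\end{equation}
So every orbit in $Z$ eventually leaves through the outer boundary. Let $Z_i$ be the set of points that leave after exactly $i$ steps. On $Z_1$ we have $|w|\ge\sqrt{L/2}$, so $\hat\nu(Z_1)\le C|\la|^{-1/4}\nu(\VV)$ by (\ref{transfer}). In the same way, $\hat\nu(Z_{i+1})\le\hat\nu(Z_i)/5$. This proves (\ref{up}).

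Next, let $\rho$ be small and $L/|\la|\le r\le\rho$. Take the largest $j\le p$ with $|\la_j|\le\eps/(8r^2)$. Then $|\la_j|\ge C^{-1}r^{-2}$. For $j<p$ this holds because $|\la_{j+1}/\la_j|$ is bounded, and for $j=p$ because $|\la|r^2\ge\kappa^2$. By (\ref{univalent}) and the Koebe Lemma, $g^j$ is two-to-one on the annulus $\{r\le|z|<2r\}$, with $|Dg^j|\ge C^{-1}r^{-1}$. So this annulus has measure at most $Cr^s\nu(\VV)$. Summing over dyadic $r$ and using (\ref{up}), we obtain
$$\nu(\D_\rho)\le C(\rho+|\la|^{-1/4})\,\nu(\VV)+\hat\nu(\UU),$$
with $C$ independent of $\rho$. Insert this into Lemma \ref{outer}. If $\rho$ is small and $p$ is large, the multiple of $\nu(\VV)$ is absorbed by the left-hand side, and (\ref{down}) follows.
\end{proof}

\section{Prescribing the dimension}\label{spectrum}

\subsection{Little Mandelbrot copies}

We first recall how little copies accumulate on a Misiurewicz parameter \cite{DH,Mc2}.

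\begin{lem}\label{copies}
Let $c_0$ be a Misiurewicz parameter, and let $\Lambda$ be the multiplier of the cycle on which its critical orbit lands. There are $\eps_1>0$, integers $p_n\to\infty$, and univalent maps $\sigma_n:\D_5\to\C$ converging uniformly to $c_0$, such that for $c=\sigma_n(c')$:
\begin{enumerate}
\item $P_c^j(0)\in\D_{5/2}\smallsetminus\D_{2\eps_1}$ for $0<j<p_n$;
\item the rescaled return map of order $p_n$ has inner parameter $c'$, and $|\la|\asymp|\Lambda|^n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_{c_0}^l(0)$ be periodic of period $k$. For $c$ near $c_0$, let $\Lambda_c$ be the multiplier of the continuation of this point, and let $\Theta_c:\C\to\C$ be its normalized linearizing map, $P_c^k(\Theta_c(w))=\Theta_c(\Lambda_cw)$. Write $P_c^l(0)=\Theta_c(u(c))$ with $u(c_0)=0$. By transversality \cite{DH}, $u'(c_0)\ne0$. Choose $w_0$ with $\Theta_{c_0}(w_0)=0$. Since $0$ is not postcritical, $\Theta_{c_0}'(w_0)\neq0$.

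Put $p_n=l+kn$ and $c=c_0+\Lambda^{-n}w/u'(c_0)$. As $n\to\infty$, locally uniformly in $w$,
$$P_c^{p_n}(0)\to\Theta_{c_0}(w),\qquad\Lambda^{-n}\la\to\mathrm{const}\cdot\Theta_{c_0}'(w),$$
with a nonzero constant. So $\Lambda^{-n}c'$ converges to a function of $w$ with a simple zero at $w_0$. Inverting it near $w_0$ gives $\sigma_n$ and (2).

For these parameters $w\to w_0$. Hence the critical orbit before time $p_n$ stays uniformly close to the union of the postcritical set of $P_{c_0}$ and a strictly backward orbit of $0$ converging to the cycle. This union is a compact subset of $\overline\D_2\smallsetminus\{0\}$, which gives (1).
\end{proof}

We always use this $\eps_1$ in \S\ref{return}. For large $n$ the maps $H$, $c'\in\D_5$, form a quadratic-like family close to $(P_{c'})$. By \cite{DH}, its connectedness locus is a little copy $M_n\subset\sigma_n(\D_5)$ of period $p_n$, and straightening of $H$ is a homeomorphism $\chi:M_n\to M$.

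Call a Misiurewicz parameter {\it admissible} if it is not renormalizable and its critical orbit does not land at $\alpha$. For instance, $-2$ is admissible.

\begin{lem}\label{maximal}
Let $c_0$ be admissible and $r>0$. If $c$ is close enough to $c_0$ and $P_c$ is renormalizable with period $p$, then $P_c^{ip}(0)\in\D_r$ for all $i\ge0$. In particular, for large $n$, $p_n$ is the smallest renormalization period on $M_n$.
\end{lem}

\begin{proof}
By Yoccoz's theorem, some critical piece of $P_{c_0}$ lies in $\D_{r/2}$. Since the critical orbit does not land at $\alpha$, this piece persists and lies in $\D_r$ for nearby $c$. These $c$ lie in the same wake as $c_0$, outside its satellite copy, so they are not immediately renormalizable. Thus the little Julia set about $0$ contains no preimage of $\alpha$, and lies inside the critical piece. For the last assertion take $r=\eps_1$.
\end{proof}

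\subsection{Misiurewicz maps of intermediate dimension}

\begin{prop}\label{misiurewicz}
The numbers $\de(c)$, with $c$ admissible, are dense in $[1,2]$.
\end{prop}

\begin{proof}
Let $1<t_-<t<2$. By (H3) there is $c'_0\in\D_4\smallsetminus M$ with $t_-<\de(c'_0)<t$. We apply Lemma \ref{copies} at $c_0=-2$, where $\de(c_0)=1$ and $\Lambda=4$.

Choose $j_0$ with $|P_{c'_0}^{j_0}(0)|>30$. Then choose $\rho$ small enough for Lemma \ref{outer} at $c_0'$, and such that on $\overline\D_\rho$ we have $|P^{j_0}_{c'_0}|>30$ and $P^i_{c_0'}\ne0$ for $1\le i\le j_0$. Let $B\subset\D_4\smallsetminus M$ be a small disk about $c'_0$. For large $n$ and all $c'\in B$, the rescaled return map $H$ of $P_c$, $c=\sigma_n(c')$, then has the following properties. Lemma \ref{outer} applies to it; $\de(c)\ge\de(H)>t_-$ by (H2); and
\begin{equation}\label{escape}
20\le|H^{j_0}(w)|\le C,\qquad|DH^{j_0}(w)|\asymp|w|\qquad\text{for }w\in\D_\rho.
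\end{equation}
Fix a repelling periodic point of $P_{-2}$ in $\D_{\kappa^2/3}$, and let $b=b(c)$ be its continuation. It is different from $0$ and $\alpha$.

\smallskip
{\it Step 1: for infinitely many $n$ there are $c'\in B$ and $j$ with $2^j\le Cn$ and $H^j(0)=\la b$.}

Let $\xi(c')=P_{c'}^{j_1}(0)$ with $j_1\ge j_0$ large. On $B$ we have $\log\xi=2^{j_1-1}\log\Phi_M+o(1)$ as $j_1\to\infty$, where $\Phi_M$ is the Riemann map of $\C\smallsetminus M$. So we can fix $j_1$ for which $|\xi|$ on $B$, and $|\log\xi-\log\xi(c'_0)|$ on the boundary of $\frac12B$, both exceed any prescribed absolute constant.

For large $i$ put $n=\lfloor2^i\log|\xi(c_0')|/\log4\rfloor$. Let $b_0=\la b$, so that $|b_0|\le L^2/2$. By (\ref{quadratic}) and (\ref{Z}), as long as $|b_k|\ge200$ we can choose $b_{k+1}\in\D_L\smallsetminus\UU$ with $H(b_{k+1})=b_k$, depending holomorphically on $c'\in B$, and
$$\bigl|\log|b_{k+1}|-\tfrac12\log|b_k|\bigr|\le\tfrac1{20}.$$
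Since $|b_0|\asymp4^n$, we can make $i$ such steps, and $\bigl|\log|b_i|-\log|\xi(c_0')|\bigr|\le1$ on $B$ for large $i$. Hence on $\frac12\overline B$ a branch of $\log b_i$ differs from $\log\xi(c_0')$ by at most an absolute constant. Also $H^{j_1}(0)\to\xi$ uniformly on $B$ as $n\to\infty$. By Rouch\'e's theorem, $\log H^{j_1}(0)-\log b_i$ vanishes at some $c'\in\frac12B$. Take $j=j_1+i$.

\smallskip
For $c=\sigma_n(c')$ the critical orbit lands on the cycle of $b$, so $c$ is a Misiurewicz parameter. This cycle stays away from $0$ as $n\to\infty$. By Lemma \ref{maximal}, $c$ is not renormalizable for large $n$, so it is admissible.

\smallskip
{\it Step 2: $\de(c)\le t$ for large $n$.}

Otherwise (H1) gives an $s$-subconformal measure $\nu$ on $J(P_c)$, $s\in[t,2]$, which we normalize by $\nu(\VV)=1$. Since $\nu(\A)=0$, Lemma \ref{linear} for $P_c$ and Lemma \ref{outer} for $H$ give
$$1\le C\hat\nu(\VV)\le C\hat\nu(\D_\rho)+C|\la|^{-1/4}.$$
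Here and below the constants do not depend on $n$. We reach a contradiction by showing that $\hat\nu(\D_\rho)\to0$.

Let $r_1=|\la|^{-1/10}$. By (\ref{transfer}), (\ref{escape}) and (\ref{up}),
$$\hat\nu(\D_\rho\smallsetminus\D_{r_1})\le Cr_1^{-2}|\la|^{-1/4}\to0.$$
Now let $r/2\le|w|<r\le r_1$. Then $H^{j_0}(w)/H^{j_0}(0)=1+O(r^2)$. For $j_0\le k<j$ we have $20\le|H^k(0)|\le0.8L$. On $\D_L\smallsetminus\UU$ the map $H$ expands the metric $|dw|/|w|$ by a factor at most $3$, and $3^jr_1^2\le Cn^2r_1^2\to0$. So by induction on $k$ the orbit of $w$ follows that of $0$ inside $\D_L\smallsetminus\UU$, and
$$\la^{-1}H^j(w)\in\D_{Cn^2r^2}(b),\qquad|DH^j(w)|\ge C^{-1}r.$$
Since $b$ is a repelling periodic point, (\ref{transfer}) gives $\nu(\D_\tau(b))\le C\tau^s$ for all $\tau>0$. The map $H^j$ has at most $2^j\le Cn$ sheets. Hence
$$\hat\nu(\D_r\smallsetminus\D_{r/2})\le Cn\,r^{-s}(n^2r^2)^s\le Cn^5r.$$
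Summing over dyadic $r$, we get $\hat\nu(\D_{r_1})\le Cn^5r_1\to0$, because $|\la|\asymp4^n$.
\end{proof}

\subsection{Infinitely many levels}

\begin{lem}\label{persistence}
For a Misiurewicz parameter $c_0$ there is $\eta>0$ such that the following holds for any $\eta'>0$ and all large $n$. If $g$ is $\eta$-close to $P_{c_0}$ and hybrid equivalent to $P_c$ with $c\in M_n$, then $g$ is $p_n$-free with $|c'|\le3$. Its rescaled return map $H$ is hybrid equivalent to $P_{\chi(c)}$ and $\eta'$-close to it.
\end{lem}

\begin{proof}
A map that is $\eta$-close to $P_a$, $|a|\le5$, can be glued to $P_a$ along a fundamental annulus with dilatation $1+O(\eta)$. So if its Julia set is connected, then as $\eta\to0$ its straightening conjugacy tends to the identity on $\UU$, and its straightening tends to $P_a$, uniformly in $a$.

By Lemma \ref{copies}(1), $g$ is therefore $p_n$-free if $\eta$ is small. Moreover, $g$ is renormalizable with period $p_n$, and for large $n$ its little filled Julia set $K'\ni0$ lies in $\D_{\kappa^2/4}$. On the circle $|z|=L/|\la|$ we have $|g^{p_n}(z)-g^{p_n}(0)|\ge0.99\kappa^2$ by (\ref{quadratic}). Since $K'$ is connected and $g^{p_n}$-invariant, it follows that $\la K'\subset\D_L$.

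Thus the $H$-orbit of $0$ stays in $\D_L$, which by (\ref{quadratic}) forces $|c'|\le3$. So $H$ is $O(1/|\la|)$-close to $P_{c'}$ and has connected Julia set. By uniqueness of the renormalization of a given period \cite[\S7]{Mc1}, $H$ is hybrid equivalent to $P_{\chi(c)}$. Applying the first paragraph to $H$, we get $c'-\chi(c)\to0$ as $n\to\infty$.
\end{proof}

Now let $c_0,c_1,\dots$ be Misiurewicz parameters. For each $k$ let $M^k$ be one of the little copies that Lemma \ref{copies} attaches to $c_k$. By compactness there is a parameter $c$ {\it with combinatorics $(M^k)$}, meaning that $c\in M^0$ and its successive straightenings lie in $M^1,M^2,\dots$.

\begin{prop}\label{tower}
Suppose that $\de(c_k)<t\le2$ for all $k$, and let $\tau_k>0$. Assume that for each $k$ the period of $M^k$ exceeds a certain threshold, which depends only on $t$, $c_k$, $c_{k+1}$, $\tau_k$ and $\tau_{k+1}$. Then any $c$ with combinatorics $(M^k)$ satisfies
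$$\area J(P_c)=0,\qquad\sup_k\,(\de(c_k)-\tau_k)\le\HD(J(P_c))\le t.$$
\end{prop}

\begin{proof}
Let $C_k\ge1$ be the constant of Lemma \ref{linear} at $c_k$. Let $\eta_k$ be small enough for Lemmas \ref{linear} and \ref{persistence} at $c_k$, and such that $\de(g)\ge\de(c_k)-\tau_k$ for all $g$ that are $\eta_k$-close to $P_{c_k}$.

Put $g_0=P_c$, and let $g_{k+1}$ be the rescaled return map of $g_k$ whose order is the period of $M^k$. Denote its scaling factor by $\la^{(k)}$. We take the thresholds so large that $M^k\subset\D_{\eta_k/2}(c_k)$, that Lemma \ref{linear} applies, that Lemma \ref{persistence} applies with $\eta'=\eta_{k+1}/2$, and that
\begin{equation}\label{threshold}
|\la^{(k)}|^{1/4}\ge4C_k^2C_{k+1}.
\end{equation}
By induction, $g_k$ is $\eta_k$-close to $P_{c_k}$ and its straightening lies in $M^k$. In particular, $\de(c)\ge\de(g_k)\ge\de(c_k)-\tau_k$ by (H2).

Let $\nu_0$ be an $s$-subconformal measure on $J(P_c)$ with $s\in[t,2]$. Put $\nu_{k+1}=\hat\nu_k|\VV$, $m_k=\nu_k(\VV)$ and $a_k=\nu_k(\A)$. Lemma \ref{linear} gives
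$$m_k\le C_k(a_k+m_{k+1}),\qquad a_{k+1}\le C_k|\la^{(k)}|^{-1/4}m_k.$$
We claim that $m_k\le2C_km_{k+1}$ for all $k$. This holds for $k=0$ because $a_0=0$. If it holds for $k$, then $C_{k+1}a_{k+1}\le m_{k+1}/2$ by (\ref{threshold}), so it holds for $k+1$. Consequently
$$m_0\le\nu_0(\D_{r_k})\prod_{i<k}2C_i,\qquad\text{where }r_k=200\prod_{i<k}|\la^{(i)}|^{-1}.$$

If $\nu_0$ is the area on $J(P_c)$, the right-hand side tends to $0$ by (\ref{threshold}). So $\area J(P_c)=0$. If $\nu_0$ is carried by a hyperbolic set, the right-hand side vanishes for large $k$, since that set avoids $0$. By (H1), $\de(c)\le t$. Finally, an infinitely renormalizable map has no Siegel disks, so $\HD(J(P_c))=\de(c)$ by Theorem B.
\end{proof}

\subsection{Proof of Theorem A}

(i) Let $1<t_-<t<2$. By Proposition \ref{misiurewicz} there is an admissible $c_*$ with $t_-<\de(c_*)<t$. Apply Proposition \ref{tower} with $c_k=c_*$ and $\tau_k=\de(c_*)-t_-$ for all $k$. The threshold does not depend on $k$, so we can use the same copy on all levels. We obtain $c$ with $t_-\le\HD(J(P_c))\le t$. By Lemma \ref{maximal}, if the period is large, the maps $g_k$ are precisely the successive renormalizations of $P_c$. So the combinatorics is stationary. The $g_k$ are close to a polynomial on $\VV$, which gives {\it a priori} bounds.

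(ii) Let $c_0$ be any Misiurewicz parameter with $\HD(J(P_{c_0}))<d$, for example $c_0=-2$. By Proposition \ref{misiurewicz}, choose admissible $c_1,c_2,\dots$ with $\de(c_k)<d$ and $\de(c_k)\to d$. Proposition \ref{tower} with $t=d$ and $\tau_k\to0$ gives $\area J(P_c)=0$ and $\HD(J(P_c))=d$. The copy $M^0$, and hence $c$, can be taken arbitrarily close to $c_0$. As in (i), for large periods the $g_k$ include all but finitely many renormalizations of $P_c$, so $P_c$ has {\it a priori} bounds. \qed

\section{Remarks and open problems}\label{problems}

\subsection{Bounded type}

Taking the sequence $c_0,c_*,c_*,\dots$ in Proposition \ref{tower} gives a local form of Theorem A(i). In any neighborhood of a Misiurewicz parameter $c_0$, the dimensions of Feigenbaum Julia sets are dense in $[\de(c_0),2]$. To hit a prescribed value exactly we need infinitely many different $c_k$, and so unbounded periods.

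\begin{problem}
Is every $d\in(1,2)$ the dimension of the Julia set of a Feigenbaum quadratic polynomial?
\end{problem}

\subsection{Siegel disks and higher degree}

Lemma \ref{bishop} accounts only for the area outside $K$. For a Siegel map, the area of the bounded Fatou components near $J$ is not controlled by our argument.

\begin{problem}
Is $\HD_\hyp(J)=\HD(J)$ for Siegel quadratic polynomials with $\area J=0$, in particular for rotation numbers of bounded type?
\end{problem}

Proposition \ref{dense} relies on the puzzle and on the presence of a single critical point.

\begin{problem}
Can the assumption $J\not\subset\OO$ be removed from Theorem C?
\end{problem}

\end{document}
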